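\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\ee}{\mathbb{E}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\ve}{\varepsilon}
\newcommand{\hS}{\widehat S}
\newcommand{\tS}{\widetilde S}
\newcommand{\pt}[1]{\langle #1\rangle}

\begin{document}
\title[Non-Gaussian fluctuations in first-passage percolation]{Failure of the central limit theorem in planar first-passage percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The fluctuations of first-passage times on the square lattice have long been predicted to be non-Gaussian. This article proves that no centering and scaling of the passage time produces a Gaussian limit, in any direction where the limit shape is not flat to infinite order. Such directions always exist. The result covers all continuous edge-weight distributions with an exponential moment, and assumes nothing about scaling exponents.
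\end{abstract}
\maketitle

\section{Introduction}

Attach i.i.d.\ non-negative weights $\omega_e$ to the nearest-neighbor edges of $\zz^2$. By a path we mean a self-avoiding lattice path, and $\omega(\pi)$ denotes the sum of the weights along the path $\pi$. For $u\in\rr^2$ let $[u]$ be the lattice point with $u\in[u]+[0,1)^2$. The first-passage time $T(u,v)$ is the least weight of a path from $[u]$ to $[v]$, and a minimizing path is called a geodesic. We assume throughout that
\begin{equation}\label{assume}
\ee e^{\alpha\omega_e}<\infty\ \text{ for some }\alpha>0,\qquad \pp(\omega_e=\omega_{\min})<1/2,
\end{equation}
where $\omega_{\min}$ is the infimum of the support. The second condition is automatic for continuous distributions. Under \eqref{assume}, geodesics exist and
\[
g(x):=\lim_{n\to\infty}\frac{\ee T(0,nx)}{n}
\]
is a norm on $\rr^2$. Its unit ball is called the limit shape. See \cite{kesten86,adh17} for background.

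The passage time $T(0,nx)$ satisfies a law of large numbers, and it is a basic question whether it satisfies a central limit theorem. The Kardar--Parisi--Zhang theory \cite{kpz86} predicts fluctuations of order $n^{1/3}$. The limit law is expected to be of Tracy--Widom type, as it is for certain exactly solvable models of last-passage percolation \cite{bdj99,johansson00}. To my knowledge, however, a Gaussian limit has not been excluded for any distribution satisfying \eqref{assume}, in any direction.

Gaussian limits do occur in closely related situations. Kesten and Zhang \cite{kz97} proved a central limit theorem for critical first-passage percolation on $\zz^2$, where $\pp(\omega_e=0)=1/2$. Chatterjee and Dey \cite{cd13} proved one for paths confined to a strip of width $n^a$ with $a<1/3$.

The known results on the size of the fluctuations do not decide the question. The variance is $O(n)$ by Kesten \cite{kesten93}, and the method of Benjamini, Kalai and Schramm \cite{bks03} saves a logarithm. Newman and Piza \cite{np95} gave a logarithmic lower bound, and a polynomial one in directions of curvature. Chatterjee \cite{chatterjee13} proved the relation $\chi=2\xi-1$ between the fluctuation and wandering exponents, assuming that they exist uniformly in the direction; see also \cite{ad14}.

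More is known in the presence of extra symmetry or extra hypotheses. For rotationally invariant models, Basu, Sidoravicius and Sly \cite{bss23} proved the scaling relation up to constant factors, and power savings in the variance have since been obtained \cite{bss26,abr26}. In last-passage percolation, Ganguly and Hegde \cite{gh23} deduced the Tracy--Widom tail exponents from hypotheses that include curvature and concentration at scale $n^{1/3}$. Neither approach applies as it stands to the lattice model.

To state the result, let $x^\perp$ be the rotation of $x$ by a right angle, and put
\[
\Delta_x(\theta):=g(x+\theta x^\perp)+g(x-\theta x^\perp)-2g(x).
\]
Say that $x\ne0$ is of \emph{finite type} if there is $\kappa<\infty$ such that $\Delta_x(\theta)\ge\theta^\kappa$ for some sequence of $\theta$ decreasing to $0$. Thus $x$ fails to be of finite type only if the limit shape is flat to infinite order in the direction $x$.

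\begin{thm}\label{main}
Assume \eqref{assume}, and let $x$ be of finite type. Then there are integers $n_k\to\infty$ and numbers $q_k\to\infty$ such that
\[
\frac{T(0,n_kx)-n_kg(x)}{q_k}
\]
converges in distribution to a law that is neither Gaussian nor a point mass. Consequently, there are no sequences $a_n$ and $b_n>0$ for which $(T(0,nx)-a_n)/b_n$ converges in distribution to a standard Gaussian.
\end{thm}

Every limit shape has directions of finite type, so the following statement involves no hypothesis on the shape.

\begin{cor}\label{generic}
Under \eqref{assume}, the conclusion of Theorem \ref{main} holds for all $x$ in a dense $G_\delta$ subset of the set of extreme points of the limit shape.
\end{cor}

For exponential weights, the recent preprint \cite{openai26} proves that the limit shape is strictly convex. Combined with that result, the corollary shows that the central limit theorem fails for the exponential model in a dense $G_\delta$ set of directions. The preprint is not used anywhere else.

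The shape enters the proof only through a lower bound on the fluctuations. The main work goes into the next theorem, which applies to every direction.

\begin{thm}\label{general}
Assume \eqref{assume}, and let $x\neq0$. Suppose that for some $\chi>0$,
\begin{equation}\label{growth}
\ee|T(0,nx)-ng(x)|\ge n^\chi\quad\text{for infinitely many }n.
\end{equation}
Then the conclusion of Theorem \ref{main} holds.
\end{thm}

Every direction is believed to be of finite type and to satisfy \eqref{growth}, but I do not prove this. In particular, the theorems do not by themselves settle the case of a prescribed direction such as a coordinate axis. They also do not identify the limit law, and the proof uses planarity.

The starting point is the argument of Chatterjee \cite{chatterjee13}. He compares the cost of a sideways displacement with the size of the fluctuations, cuts a long passage into blocks, and uses the Harris inequality to show that the hypothesis to be refuted makes the variance grow too quickly with the number of blocks. Here the hypothesis to be refuted is Gaussianity. Since this concerns the shape of a distribution, the comparison must be accurate up to constant factors. The use of selected scales and chaining for that purpose follows \cite{bss23}. The contradiction comes from the classical asymmetry between the two large deviation tails of the passage time \cite{gk84,kesten86,cz03}, which we establish on the scale of the fluctuations.

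Section \ref{sketch} outlines the argument, and Section \ref{apriori} collects standard estimates. Section \ref{curv} deduces Theorem \ref{main} and Corollary \ref{generic} from Theorem \ref{general}. The latter is proved in Sections \ref{scales}--\ref{final}.

\section{Proof sketch}\label{sketch}

Choose a length $N$, and let $q$ be the typical size of $T(0,Nx)-Ng(x)$. Suppose that along a sequence of such choices,
\[
\frac{T(0,LNx)-LNg(x)}{q}\ \longrightarrow\ X_L
\]
in distribution, for each integer $L\ge1$. If $X_1$ is a non-degenerate Gaussian, then $p:=\pp(X_1<-1)$ is positive. Asking each of $L$ consecutive blocks to be fast gives $\pp(X_L\le-L)\ge p^L$. If $X_L$ is also Gaussian, its variance must therefore be at least of order $L$, and so $\pp(X_L>5L)\ge e^{-CL}$. We contradict this by showing that
\begin{equation*}
\lim_{L\to\infty}\frac1L\log\pp(X_L>5L)=-\infty.\tag{$\star$}
\end{equation*}

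The reason for ($\star$) is that a slow passage requires many parallel routes to be slow at once. To use this, we need a width $W$ with two properties. A path must be able to move sideways by $W$ at a cost of order $q$. Also, geodesics of length $N$ must stay within distance of order $W$, so that routes a bounded multiple of $W$ apart are independent. This is the balance behind the relation $\chi=2\xi-1$.

In \cite{chatterjee13} the width is read off from the curvature of $g$. We instead \emph{define} $W$ by the first property. The second then follows from planarity. A geodesic that wanders far crosses every line parallel to $x$ on its way out and back, and so supplies cheap sideways moves of all intermediate sizes. At a scale where $W$ does not grow abruptly, this is impossible. Hypothesis \eqref{growth} is used only to find such scales.

It remains to show that $X_1$ is not a constant. The danger is that the non-random part $\ee T(0,Nx)-Ng(x)$ might dwarf the fluctuations. We consider all pairs of displacement and cost that retain positive probability in the limit. Cutting paths into small pieces and reassembling them shows that these pairs form a convex cone. If $X_1$ were a positive constant, a plane separating this cone would give a lower bound for the cost of all short paths. A Peierls argument extends the bound to arbitrarily long paths, where it contradicts the definition of $g(x)$.

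\section{A priori bounds}\label{apriori}

The letters $c$ and $C$ denote positive constants that may change from line to line. We use four known results.

The first is Kesten's path estimate \cite[Proposition 5.8]{kesten86}. For any i.i.d.\ non-negative weights whose atom at zero has mass less than $1/2$,
\begin{equation}\label{long}
\pp(\text{some path from $0$ with at least $m$ edges has weight}<cm)\le Ce^{-cm}.
\end{equation}

Second, Kesten \cite{kesten93} and Alexander \cite{alexander97} proved that for $v\in\zz^2$ with $|v|\ge2$ and $0\le r\le c|v|$,
\begin{gather*}
\pp\bigl(|T(0,v)-\ee T(0,v)|>r|v|^{1/2}\bigr)\le Ce^{-cr},\\
0\le\ee T(0,v)-g(v)\le C|v|^{1/2}\log|v|.
\end{gather*}
For pairs of points at distance less than $\sqrt n$ we can instead bound $T$ by the weight of a fixed path. A union bound then gives, for every fixed $A$,
\begin{equation}\label{shape}
\pp\bigl(|T(u,v)-g(v-u)|\le n^{3/5}\text{ for all }|u|,|v|\le An\bigr)\to1.
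\end{equation}

The third is the Harris inequality \cite{harris60}: decreasing events are positively correlated.

The fourth is the BK inequality \cite{bk85}, in the following form. Let $\mathcal P_1,\dots,\mathcal P_m$ be finite families of paths, and let $h_i$ be a deterministic function on $\mathcal P_i$. The probability that there are edge-disjoint $\pi_i\in\mathcal P_i$ with $\omega(\pi_i)\le h_i(\pi_i)$ for all $i$ is at most
\[
\prod_{i=1}^m\pp\bigl(\omega(\pi)\le h_i(\pi)\text{ for some }\pi\in\mathcal P_i\bigr).
\]

Moving an endpoint by a bounded distance changes $T$ by at most the weight of a path of bounded length. We may therefore normalize $x$ so that $g(x)=1$. Fix a linear functional $\ell\le g$ with $\ell(x)=1$, and a unit vector $y$ with $\ell(y)=0$. Write $(t,s)$ for the point $tx+sy$, and call $t$ its \emph{time} and $s$ its \emph{height}. The \emph{cost} of a path $\pi$ from $[u]$ to $[v]$ is $S(\pi):=\omega(\pi)-\ell([v]-[u])$, and the least cost is
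\[
S(u,v):=T(u,v)-\ell([v]-[u]).
\]
This satisfies the triangle inequality. Since $\ee S(u,v)\ge0$, we also have
\begin{equation}\label{absS}
\ee|S(u,v)|\le2\,\ee S(u,v)_+.
\end{equation}
The variable $S(u,u+v)$ has the law of $S(0,v')$ for some lattice point $v'$ with $|v'-v|\le2$. Hence translation by a real vector affects it only by an error that is bounded in $L^1$. We refer to this as \emph{rounding}.

To obtain independence, let $\hS(u,v)$ be the least cost among paths that stay within distance $C_0(1+|v-u|)$ of $u$. Take $C_0$ large. Comparison with a fixed shortest lattice path, together with \eqref{long} and the Cauchy--Schwarz inequality, gives
\begin{equation}\label{local}
\pp\bigl(\hS(u,v)\ne S(u,v)\bigr)\le Ce^{-c|v-u|},\qquad 0\le\ee\bigl(\hS(u,v)-S(u,v)\bigr)\le C.
\end{equation}
There is an integer $D$ with the following property. Let $m\ge1$, suppose that $\ell(u_i)=\ell(u_0)+im$, and suppose that both coordinates of $v_i-u_i$ are at most $m$ in absolute value. Then
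\begin{equation}\label{indep}
\text{the $\hS(u_i,v_i)$ with $i$ in one residue class mod $D$ are independent.}
\end{equation}
Indeed, they depend on the weights in disjoint discs.

\section{Curvature bounds}\label{curv}

The next proposition is a version of the Newman--Piza bound \cite{np95}. The proof uses the coupling method of \cite{chatterjee19,bc20}; see also \cite{dhhx20}.

\begin{prop}\label{poly}
If $x$ is of finite type, then \eqref{growth} holds for some $\chi>0$.
\end{prop}

\begin{proof}
We may take $\kappa\ge1$. Let $\theta\to0$ along a sequence with $\Delta_x(\theta)\ge\theta^\kappa$, and put $n:=\lceil\theta^{-3\kappa}\rceil$. Let $\gamma$ be a geodesic from $0$ to $nx$. By \eqref{long}, there is a constant $A>1$ such that, with probability tending to one, each vertex $z=tx+sx^\perp$ of $\gamma$ has $|t|,|s|\le(A-1)n$. The triangle inequality gives
\begin{align*}
g(z)+g(nx-z)-n&\ge g(Anx+sx^\perp)+g(Anx-sx^\perp)-2An\\
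&=An\,\Delta_x\bigl(|s|/(An)\bigr).
\end{align*}
The function $\Delta_x$ is non-decreasing on $[0,\infty)$, so the right side is at least $n^{2/3}$ when $|s|\ge A\theta n$. By \eqref{shape}, with probability tending to one, $\gamma$ lies in a deterministic rectangle containing $O(\theta n^2)$ edges.

Let $\omega'$ be an independent copy of $\omega$. Independently for each edge of this rectangle, replace $\omega_e$ by $\min(\omega_e,\omega'_e)$ with probability $p:=\theta^{-1/4}/n$. The law of a new weight has a density in $[1-p,1+p]$ with respect to the old law. Since $p^2\theta n^2\to0$, the total variation distance between the laws of the two environments tends to zero.

Put $\phi(a):=\ee\min\{(a-\omega'_e)_+,1\}$. By \eqref{assume}, estimate \eqref{long} applies to the weights $\phi(\omega_e)$. Thus $\sum_{e\in\gamma}\phi(\omega_e)\ge cn$ with probability tending to one. Given $\omega$, the replacement lowers the weight of $\gamma$ by at least a sum of independent $[0,1]$-valued variables with total mean $p\sum_{e\in\gamma}\phi(\omega_e)$. By Chebyshev's inequality it lowers $S(0,nx)$ by at least $c\theta^{-1/4}$, with probability tending to one.

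The old and new values of $S(0,nx)$ have asymptotically the same law. It follows that $\pp(|S(0,nx)|\ge c\theta^{-1/4}/2)\ge1/2-o(1)$, which gives \eqref{growth} for any $\chi<1/(12\kappa)$.
\end{proof}

Theorem \ref{main} follows from this proposition and Theorem \ref{general}. Corollary \ref{generic} then follows from the next lemma, which is a local form of the tangency argument in \cite{np95,chatterjee13}.

\begin{lmm}
The points of finite type include a dense $G_\delta$ subset of the set of extreme points of the limit shape.
\end{lmm}

\begin{proof}
The boundary points $z$ with $\Delta_z(\theta)>\theta^3$ for arbitrarily small $\theta$ form a $G_\delta$ set. All of them are extreme and of finite type.

To prove density, let $z$ be an extreme point and let $a>0$. The convex function $f(s):=g(z+sz^\perp)$ is not affine on $[-a,a]$. Let $h$ be the affine function that agrees with it at $\pm a$. For small $\ve>0$, the function $f(s)-h(s)+\ve(a^2-s^2)$ has a negative minimum on $[-a,a]$, attained at an interior point $s_0$. Hence on this interval $f$ is at least an affine function plus $\ve(s-s_0)^2$, with equality at $s_0$. By homogeneity, $\Delta_{z+s_0z^\perp}(\theta)\ge c\theta^2$ for small $\theta$. Since $a$ was arbitrary, density follows.
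\end{proof}

\section{Choice of scales}\label{scales}

Assume \eqref{growth} for the rest of the paper. Define
\[
r(n):=\sup\bigl\{\ee S(u,u+tx)_+:\ u\in\rr^2,\ 0\le t\le n\bigr\}.
\]
This function is non-decreasing and subadditive, and it is unbounded by \eqref{absS}. For integers $j\ge j_0$, where $j_0$ is a large constant, let $N_j$ be the largest integer with $r(N_j)\le2^j$. Then $N_{j+1}\ge2N_j$.

Say that $s\in\rr$ is \emph{available at level $j$} if there is $t\in[\,|s|,N_j]$ such that
\[
\pp\bigl(\hS(u,u+(t,s))\le2^j\bigr)\ge1/2\quad\text{for all }u\in\rr^2.
\]
Let $W_j$ be the largest power of $2$ such that every $s\in[-W_j,W_j]$ is available at level $j$. If $j_0$ is large, then $1\le W_j\le N_j$. The sequence $W_j$ is non-decreasing and tends to infinity.

\begin{lmm}\label{doubling}
There are a constant $B\ge1$ and levels $j_k\to\infty$ such that, for $j=j_k$,
\begin{alignat}{3}
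N_{j-i}&\ge2^{-Bi}N_j,\quad&W_{j-i}&\ge2^{-Bi}W_j\quad&&\text{for }0\le i\le j-j_0,\label{below}\\
&&W_{j+i}&\le2^{Bi}W_j&&\text{for }0\le i\le k.\label{above}
\end{alignat}
\end{lmm}

\begin{proof}
Let $f(j):=\log_2(N_jW_j)$. By \eqref{growth} and \eqref{absS}, there is $B_0\ge1$ with $f(J)\le B_0J$ for infinitely many $J$. Take such a $J$, and put $B:=20B_0$.

Consider the intervals $[a,b]\subseteq[j_0,J]$ with integer endpoints and $f(b)-f(a)>B(b-a)$. Some subfamily has the same union and covers no point more than twice. Its total length is at most $2f(J)/B\le J/10$, so the union contains at most $J/5$ integers. Choose $j\in[J/3,2J/3]$ outside the union. Since both $N_j$ and $W_j$ are non-decreasing, this $j$ satisfies \eqref{below}, and it satisfies \eqref{above} for $i\le J/3$.
\end{proof}

From now on,
\[
j:=j_k,\qquad q:=2^j,\qquad N:=N_j,\qquad W:=W_j.
\]
\emph{All statements below are asserted for sufficiently large $k$, and constants do not depend on $k$.} Note that $cq\le N\le Cq^B$. Since $r(N)\le q<r(N+1)$, rounding gives
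\begin{equation}\label{normal}
\ee S(0,Nx)_+=q+O(1).
\end{equation}
We use the rescaled coordinates and boxes
\[
\pt{t,s}:=(tN,sW),\qquad Q_R:=\{\pt{t,s}:|t|,|s|\le R\}.
\]
By \eqref{below}, there is a constant $C_1$ such that
\[
\rho(t):=C_1q\,\bigl(\max(t,1)/N\bigr)^{1/B}\ \ge\ \max(r(t),1)\quad\text{for }0\le t\le N.
\]
This polynomial decay at smaller scales turns bounds on means into bounds on exponential moments.

\begin{lmm}\label{expmom}
There is a constant $A$ such that for all $u$ and all $0\le t\le N$,
\begin{equation}\label{exp1}
\ee\exp\biggl(\frac{\hS(u,u+tx)_+}{A\rho(t)}\biggr)\le2.
\end{equation}
Moreover, for every $\lambda>0$, the quantity $\ee\exp(\lambda\hS(u,u+Nx)_+/q)$ is bounded uniformly in $u$ and in large $k$.
\end{lmm}

\begin{proof}
Fix an integer $K$ with $K^{1/B}\ge2D$. For $t\le K$, inequality \eqref{exp1} follows from \eqref{assume} if $A$ is large. Let $t>K$, and suppose that it holds at $t/K$.

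Cut the segment into $K$ equal parts. The discs defining $\hS$ for the parts lie inside the disc for the whole segment, so $\hS$ is subadditive along this partition. Let $Y_i$ be the value of $\hS_+/\rho(t/K)$ on the $i$th part. Then $\ee Y_i\le C$ by \eqref{local}, and $\ee e^{Y_i/A}\le2$. Splitting according to whether $Y_i\le\sqrt A$ gives
\[
\ee e^{Y_i/(2A)}\le e^{1/(2\sqrt A)}+\bigl(2C/\sqrt A\bigr)^{1/2}.
\]
Since $\rho(t)\ge2D\rho(t/K)$, H\"older's inequality and \eqref{indep} bound the left side of \eqref{exp1} by
\[
\ee\exp\biggl(\frac1{2DA}\sum_{i=1}^KY_i\biggr)\le\prod_{i=1}^K\bigl(\ee e^{Y_i/(2A)}\bigr)^{1/D}.
\]
This is at most $2$ if $A$ is large, which completes the induction.

For the second assertion, cut the segment into $K'$ equal parts, with $K'$ a constant so large that $D\lambda A\rho(N/K')\le q$. Then apply \eqref{exp1}, \eqref{indep} and H\"older's inequality.
\end{proof}

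The next lemma lets us move the endpoints of a path at little cost, even when they are chosen after looking at the environment.

\begin{lmm}\label{cont}
For every $R$ and $\delta>0$ there are $\tau,\ve\in(0,\delta)$ such that, with probability at least $1-\delta$,
\[
S(u,v)\le\delta q\quad\text{for all }u,v\in Q_R\text{ with }v-u\in\pt{\tau,0}+Q_\ve.
\]
The same bound holds for each translate of $Q_R$.
\end{lmm}

\begin{proof}
Put $n_i:=2^{-i}N$ and $w_i:=W_{\max(j-i,j_0)}$, so that $w_i\ge2^{-Bi}W$. The grids $G_i:=\{(an_i,bw_i):a,b\in\zz\}$ increase with $i$. Let $I:=\lfloor\log_2N\rfloor\ge j-j_0$, and let $i_0$ be a large constant.

For $i_0\le i\le I$, a \emph{link of rank $i$} is a pair of points $u$ and $v=u+(t,s)$ with
\[
Di^2n_i\le t\le i^3n_i,\qquad|s|\le w_i,
\]
where we require $s=0$ if $i>j-j_0$. We claim that every such link satisfies
\begin{equation}\label{link}
\pp\bigl(S(u,v)>Ci^52^{-i/B}q\bigr)\le Ce^{-ci^2}.
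\end{equation}
If $s=0$, this follows from \eqref{exp1}. Otherwise $s$ is available at level $j-i$, by a move that takes time at most $N_{j-i}\le n_i$. Attempt this move from each of the points $u+aDn_ix$, $0\le a<i^2$. The attempts are independent, so one of them has cost at most $2^{-i}q$, except with probability $2^{-i^2}$. Each attempt is joined to $u$ and to $v$ by segments parallel to $x$. By \eqref{exp1}, the value of $S$ on each of these $2i^2$ segments is at most $i^2A\rho(i^3n_i)$, except with total probability $4i^2e^{-i^2}$. This proves \eqref{link}.

There are at most $C2^{2(B+1)i}$ pairs of points in $G_{i+1}\cap Q_{R+1}$. So if $i_0$ is large, then with probability at least $1-\delta/2$ the cost bound in \eqref{link} holds for all $i$ and all links of rank $i$ between such points.

Set $\tau:=i_0^32^{-i_0-1}$ and $\ve:=2^{-Bi_0}$, and take $u,v$ as in the statement. Obtain $u_I\in G_I$ by rounding both coordinates of $u$ down. For $i=I-1,\dots,i_0$, choose $u_i\in G_i$ as follows. Its height is that of $u$, rounded down to a multiple of $w_i$. Its time exceeds that of $u_{i+1}$ by an amount between $Di^2n_i$ and $(Di^2+1)n_i$. Define $v_i$ from $v$ in the same way, but moving backwards in time.

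Then $(u_{i+1},u_i)$ and $(v_i,v_{i+1})$ are links of rank $i$. Together they take time $O(i_0^2n_{i_0})$, so $(u_{i_0},v_{i_0})$ is a link of rank $i_0$ when $i_0$ is large. All these points lie in $Q_{R+1}$.

Finally, $|u-u_I|$ and $|v-v_I|$ are bounded. With probability tending to one, all weights near $Q_{R+1}$ are at most $C\log N=o(q)$. Hence
\[
S(u,v)\le Cq\sum_{i\ge i_0}i^52^{-i/B}+o(q),
\]
which is at most $\delta q$ for large $i_0$. For a translate of $Q_R$, translate the grids.
\end{proof}

\section{The cost of moving sideways}\label{sideways}

We now show that cheap paths stay within distance of order $W$. The first step is to rule out large negative costs, for any displacement in height. If they were common, a path could collect them repeatedly and travel faster than $g$ allows.

\begin{lmm}\label{gain}
For every $R$ there is $C$ such that
\[
\ee S(u,u+\pt{t,s})_-\le Cq\quad\text{for all }u\in\rr^2,\ |t|\le R,\ s\in\rr.
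\]
\end{lmm}

\begin{proof}
By rounding, it is enough to consider $S(0,v)$ for a lattice point $v$ with $|\ell(v)|\le(R+1)N$. We always have $S(0,v)\ge-(R+1)N$. By \eqref{long}, there is a constant $R_1$ such that $\pp(S(0,v)<0)\le Ce^{-cN}$ when $|v|>R_1N$. So assume that $|v|\le R_1N$.

Let $b:=[ANx]$, with $A$ a large constant. Starting from $Z_0=0$, define
\[
Z_i':=\begin{cases}Z_i+v&\text{if }\hS(Z_i,Z_i+v)<0,\\ Z_i&\text{otherwise,}\end{cases}
\qquad Z_{i+1}:=Z_i'+b.
\]
For large $A$, the time increases by at least $AN/2$ at each step, and the discs inspected in the successive tests are disjoint. Thus each $\hS(Z_i,Z_i+v)$ has the law of $\hS(0,v)$.

Fix a large constant $D'$, and condition on the weights inspected in the tests with index at most $i-D'$. There remain at most $D'+1$ possible values of $Z_i'$. For each such value $z$, the disc defining $\hS(z,z+b)$ is disjoint from the inspected discs. Summing over these values gives
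\[
\ee\hS(Z_i',Z_{i+1})_+\le(D'+1)\,\ee\hS(0,b)_+\le Cq.
\]
Consequently,
\[
\ee S(0,Z_m)\le m\bigl(Cq-\ee\hS(0,v)_-\bigr).
\]
Let $m\to\infty$ with $k$ fixed. We have $|Z_m|=O(m)$, and $S(0,Z_m)/m$ is bounded below. Since $\ell\le g$, estimate \eqref{shape} gives $\liminf\ee S(0,Z_m)/m\ge0$. Hence $\ee\hS(0,v)_-\le Cq$, and \eqref{local} completes the proof.
\end{proof}

The \emph{$R$-gate at $u$} is the set of lattice points within distance $2$ of the segment $u+\{\pt{t,0}:|t|\le R\}$. Let $H_R(u,s)$ be the minimum of $S(v,v')/q$ over $v$ in the $R$-gate at $u$ and $v'$ in the $R$-gate at $u+\pt{0,s}$.

\begin{lmm}\label{tight}
For every $R$ and $\eta>0$ there is $G$ such that each of the following events has probability at least $1-\eta$, for all $u$ and $s$.
\begin{itemize}
\item[(i)] $S(v,v')\ge-Gq$ for all $v,v'\in u+Q_R$.
\item[(ii)] $S(u+\pt{-R-1,0},\,u+\pt{R+1,s})\le(H_R(u,s)+G)q$.
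\item[(iii)] $H_R(u,s)\ge-G$.
\end{itemize}
\end{lmm}

\begin{proof}
Apply Lemma \ref{cont} with $R+1$ and a small $\delta$.

For (i), take a net of $u+Q_{R+1}$ with mesh $\ve/2$ in rescaled coordinates. On the event of that lemma, any $v,v'\in u+Q_R$ admit net points $w,w'$ with $S(w,v)\le q$ and $S(v',w')\le q$. Thus $S(v,v')\ge S(w,w')-2q$. The net has bounded size, so Lemma \ref{gain} and Markov's inequality apply.

For (ii), use Lemma \ref{cont} around each of the two gates, with nets on the two segments extended to $|t|\le R+1$. The cost of travelling from $u+\pt{-R-1,0}$ to a point of the first net has positive part with mean at most $Cq$. The same holds for travelling from a point of the second net to $u+\pt{R+1,s}$. Markov's inequality again applies, with constants independent of $s$.

Assertion (iii) follows from (ii) and Lemma \ref{gain}.
\end{proof}

\begin{lmm}\label{costly}
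For every $R$, $G$ and $\eta>0$ there are numbers $s^*=s^*_k$ with $1\le|s^*|\le C$ such that $\pp(H_R(u,s^*)\le G)\le\eta$ for all $u$.
\end{lmm}

\begin{proof}
The constants in this proof depend on $R$, $G$ and $\eta$, but not on $s$. Suppose that $\pp(H_R(u_0,s)\le G)>\eta$ for some $u_0$, and put $v:=\pt{2R+2,s}$. By Lemma \ref{tight}(ii), rounding and \eqref{local}, there is $G_1$ such that
\[
\pp\bigl(\hS(u,u+v)\le G_1q\bigr)\ge\eta/3\quad\text{for all }u.
\]
By \eqref{long}, this forces $|v|\le CN$.

Attempt the move $v$ from each of the points $u+\pt{aA,0}$, $0\le a<m$. If $A$ and $m$ are large constants, the attempts are independent, and one of them has cost at most $G_1q$ with probability at least $0.9$. Join each attempt to $u$ and to $u+\pt{mA,s}$ by segments parallel to $x$. Markov's inequality for these $2m$ segments, together with \eqref{local}, gives a constant $G_2$ with
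\[
\pp\bigl(\hS(u,u+\pt{mA,s})\le G_2q\bigr)\ge1/2\quad\text{for all }u.
\]
We may also assume that $mAN\ge|s|W$. Choose $i$ with $2^i\ge\max(mA,G_2)$. Since $N_{j+i}\ge2^iN$, the height $sW$ is available at level $j+i$.

By the definition of $W_{j+i}$, some height $s^*W$ with $W_{j+i}<|s^*|W\le2W_{j+i}$ is not available at that level. This $s^*$ has the required property, and $1\le|s^*|\le2^{Bi+1}$ by \eqref{above}.
\end{proof}

\begin{prop}\label{confine}
For every $R$ and $\eta>0$ there is $R'$ such that, with probability at least $1-\eta$, every path with both ends in $Q_R$ and cost at most $Rq$ lies in $Q_{R'}$. The same holds if both boxes are translated by any vector.
\end{prop}

\begin{proof}
Such a path has weight at most $CN$. Apply \eqref{long} to each of the $O(N^2)$ possible starting points. This gives $R_1\ge R+2$ such that, with probability tending to one, all these paths have rescaled times in $[-R_1,R_1]$.

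Let $G$ be given by Lemma \ref{tight} for $R_1$ and $\eta/10$. Then let $s^*$ be given by Lemma \ref{costly} for $R_1$, $R+3G$ and $\eta/10$.

Suppose that the path rises above the rescaled height $R+1+|s^*|$. It then visits, in order, the $R_1$-gates at
\[
\pt{0,R+1},\qquad\pt{0,R+1+|s^*|},\qquad\pt{0,R+1}.
\]
These visits cut it into four pieces. By Lemma \ref{tight}(i) and (iii), outside an event of probability $3\eta/10$, each piece has cost at least $-Gq$. Each piece then has cost at most $(R+3G)q$. One of the two middle pieces joins gates whose heights differ by $s^*$, with the correct sign. By the choice of $s^*$, such a piece exists with probability at most $\eta/10$.

Paths that go far downwards are treated in the same way. Since $s^*$ is bounded, the result follows.
\end{proof}

By \eqref{absS}, $\ee|S(0,LNx)|\le2Lq$. Pass to a subsequence along which
\[
S(0,LNx)/q\ \longrightarrow\ X_L
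\]
in distribution for every integer $L\ge1$. The positive parts are uniformly integrable by Lemma \ref{expmom}. So \eqref{normal}, and Fatou's lemma for the negative parts, give
\begin{equation}\label{means}
\ee(X_1)_+=1,\qquad\ee X_L\ge0.
\end{equation}

\section{Proof that $X_1$ is not constant}\label{nondeg}

In view of \eqref{means}, it suffices to prove the following.

\begin{prop}\label{support}
For every $\delta>0$, $\pp(X_1\le\delta)>0$.
\end{prop}

For $z\in\rr^2$, $e\in\rr$ and $\ve>0$, let $E(z,e,\ve)$ be the event that some path from $Q_\ve$ to $\pt z+Q_\ve$ has cost at most $(e+\ve)q$. Pass to a further subsequence along which the probability of this event converges for all rational $z,e,\ve$. Define
\[
\Gamma:=\Bigl\{(z,e)\in\rr^3:\ \liminf_{k\to\infty}\pp(E(z,e,\ve))>0\text{ for every }\ve>0\Bigr\}.
\]
This set is closed and is preserved by increasing $e$. It contains the origin, and it contains $(1,0,2)$ by Markov's inequality.

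Suppose that $(z,e)\notin\Gamma$. Comparison with nearby rational parameters shows that $\pp(E(z,e,\ve))\to0$ for some $\ve>0$. A compact set disjoint from $\Gamma$ is covered by finitely many of the corresponding $\ve/4$-neighborhoods. Also, $Q_R$ is covered by boundedly many lattice translates of each $Q_{\ve/4}$. A union bound therefore gives the following fact.

\begin{itemize}
\item[($\dagger$)] Fix $R$, $G$ and $\delta>0$. With probability tending to one, whenever a path in $Q_R$ has displacement $\pt z$ and cost $eq$ with $|e|\le G$, the point $(z,e)$ is within distance $\delta$ of $\Gamma$.
\end{itemize}

\begin{lmm}\label{cone}
The set $\Gamma$ is a convex cone.
\end{lmm}

\begin{proof}
Let $(z,e),(z',e')\in\Gamma$ and $\delta\in(0,1)$. Take $\tau,\ve$ from Lemma \ref{cont}, for a large $R$. Consider the event in that lemma, the event $E(z,e,\ve/3)$, and the translate of $E(z',e',\ve/3)$ by $[\pt z+\pt{\tau,0}]$. All three are decreasing. By the Harris inequality, the probability of their intersection is bounded away from zero.

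On the intersection, the two paths can be joined at cost at most $\delta q$. So $E(z+z',e+e',3\delta)$ occurs. Hence $\Gamma$ is closed under addition.

It remains to show that $(az,ae)\in\Gamma$ when $(z,e)\in\Gamma$ and $0<a<1$. Fix $\ve>0$. By Proposition \ref{confine} and Lemma \ref{tight}(i), there are $R'$ and $G$ for which the following has probability bounded away from zero: a path realizing $E(z,e,\ve)$ lies in $Q_{R'}$, and all its subpaths have cost at least $-Gq$. The subpaths then also have cost at most $(e+\ve+2G)q$.

Partition $Q_{R'}$ into squares of rescaled side at most $\ve$. Cut the path as follows: from the current vertex, proceed to the vertex just after the last visit to the current square, or to the end of the path. No square is used twice. This gives a bounded number of pieces, each with rescaled displacement $O(\ve)$. Applying ($\dagger$) with a sufficiently small $\delta$, we find $(z_i,e_i)\in\Gamma$, $1\le i\le m$, with
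\[
|z_i|\le C\ve,\qquad\Bigl|\sum_iz_i-z\Bigr|\le C\ve,\qquad\sum_ie_i\le e+2\ve,
\]
where $C$ is an absolute constant.

We now use the rounding argument of Shapley and Folkman \cite{starr69}. Minimize $\sum\lambda_ie_i$ over the polytope
\[
\Bigl\{\lambda\in[0,1]^m:\ \sum_i\lambda_iz_i=a\sum_iz_i\Bigr\}.
\]
The minimum is at most $a\sum e_i$. It is attained at a vertex, and a vertex has at most two coordinates in $(0,1)$. Round each of these to $0$ if $e_i\ge0$, and to $1$ otherwise. We obtain a set $I$ of indices with
\[
\Bigl|\sum_{i\in I}z_i-az\Bigr|\le3C\ve,\qquad\sum_{i\in I}e_i\le ae+2\ve.
\]
The sum of the $(z_i,e_i)$ over $I$ lies in $\Gamma$. Letting $\ve\to0$ gives $(az,ae)\in\Gamma$.
\end{proof}

The proof of the next lemma counts skeletons in the manner of Alexander \cite{alexander97}; see also \cite[Section 4]{chatterjee13}. In the rescaled coordinates each step of a skeleton has only boundedly many choices, so no logarithm is lost.

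\begin{lmm}\label{zero}
The point $(1,0,0)$ belongs to $\Gamma$.
\end{lmm}

\begin{proof}
Suppose not. By Lemma \ref{cone}, some linear functional is non-negative on $\Gamma$ and negative at $(1,0,0)$. Its coefficient of $e$ is positive, because $(1,0,2)\in\Gamma$. So there are $a>0$ and $b\in\rr$ with
\[
e\ge at+bs\quad\text{for all }(t,s,e)\in\Gamma.
\]
For a path $\pi$ with displacement $\pt{t,s}$, put
\[
\tS(\pi):=S(\pi)/q-at-bs.
\]
This quantity is additive along paths.

\smallskip
\emph{Step 1: short paths have almost non-negative $\tS$.} Fix $R$, and let $Y\le0$ be the minimum of $\tS$ over all paths in a given translate of $Q_R$. By ($\dagger$) and Lemma \ref{tight}(i), applied to a slightly larger box, $Y\to0$ in probability uniformly over translates.

One edge lowers $\tS$ by at most $o(1)$. Hence a path with $\tS\le-2m\delta$ contains $m$ edge-disjoint subpaths with $\tS\le-\delta$. The BK inequality gives
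\[
\pp(Y\le-2m\delta)\le\pp(Y\le-\delta)^m.
\]
Since $\delta>0$ is arbitrary, it follows that
\begin{equation}\label{laplace}
\ee e^{-\lambda Y}\to1\quad\text{for every }\lambda>0.
\end{equation}

\smallskip
\emph{Step 2: some crossing has positive $\tS$.} Put $\eta:=660^{-2}$. We claim that there are numbers $s^*=s_k^*$, with $|s^*|$ bounded away from $0$ and $\infty$, having the following property. For each $u$, with probability at least $1-\eta$, every path from the $3$-gate at $u$ to the $3$-gate at $u+\pt{0,s^*}$ has $\tS\ge1$.

If $b=0$, use Lemma \ref{costly} with $G=6a+2$. If $b\ne0$, take $G>0$ from Lemma \ref{tight}(iii) and define $s^*$ by $-bs^*=G+6a+2$. This proves the claim.

Let $R:=3+2\sup_k|s^*_k|$. Let $Y^*$ be the minimum of $\tS$ over those gate-to-gate paths that lie in $u+Q_R$, and let $Y$ be as in Step 1 for this box. Then
\[
\ee e^{-\lambda Y^*}\le e^{-\lambda}+\eta+\bigl(\ee e^{-\lambda Y}-1\bigr).
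\]
By \eqref{laplace}, for every sufficiently large $\lambda$ and all large $k$,
\begin{equation}\label{twobounds}
\ee e^{-\lambda Y}\le2,\qquad\ee e^{-\lambda Y^*}\le2\eta.
\end{equation}

\smallskip
\emph{Step 3: the Peierls argument.} Let $\gamma$ be a geodesic from $0$ to $KNx$, where $K\to\infty$ with $k$ fixed. By \eqref{long} and \eqref{shape}, with probability tending to one,
\begin{equation}\label{geo}
\gamma\text{ has at most }CKN\text{ edges},\qquad\tS(\gamma)\le-aK/2.
\end{equation}
Here $C$ does not depend on $k$ or $\lambda$.

For $h\in\zz$, let line $h$ be $\{\pt{t,hs^*}:t\in\rr\}$. A vertex \emph{hits} a line if it is within distance $2$ of it. Cut $\gamma$ into consecutive pieces. A piece ends as soon as one of three things happens: it hits a line other than the line last hit, its rescaled time has changed by at least $1$, or $\gamma$ ends.

Label a piece by $(i,h)$, where $i$ is the integer part of its initial rescaled time and $h$ is the last line hit when it starts. The piece lies in $\pt{i,hs^*}+Q_R$. \emph{Mark} the piece if its first vertex hits line $h$ and its last vertex hits line $h+1$. A marked piece is a gate-to-gate path as in Step 2. Given one label, there are at most $15$ choices for the next. So there are at most $30^m$ sequences of labels and marks of length $m$.

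Suppose that \eqref{geo} holds and that there are $m$ pieces. At most $CK$ of them end because of their change in time. The path makes equally many transitions between lines in the two directions, and each cut of this kind interrupts at most one transition. Hence at least $m/2-C_2K$ pieces are marked, where $C_2$ does not depend on $k$ or $\lambda$.

Fix such a sequence of labels and marks. For $1\le i\le m$, let $Y_i$ be the variable $Y^*$ of the $i$th box if the $i$th piece is marked, and the variable $Y$ of that box otherwise. If $\pi_i$ is the $i$th piece, the integers $n_i:=\lceil\lambda\tS(\pi_i)\rceil$ have sum at most $m-\lambda aK/2$. Apply the BK inequality for each choice of $(n_i)$ and sum. The probability that \eqref{geo} holds with this sequence is at most
\begin{align*}
e^{m-\lambda aK/2}\prod_{i=1}^m\sum_{n\in\zz}e^{-n}\pp(\lambda Y_i\le n)
&\le e^{m-\lambda aK/2}\prod_{i=1}^m2\,\ee e^{-\lambda Y_i}\\
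&\le11^m\,\eta^{m/2-C_2K}\,e^{-\lambda aK/2},
\end{align*}
by \eqref{twobounds}. Since $30\cdot11\cdot\sqrt\eta=1/2$, summing over all sequences and all $m$ shows that \eqref{geo} has probability at most $\eta^{-C_2K}e^{-\lambda aK/2}$.

Choose $\lambda$ large, with $\lambda a/2>C_2\log(1/\eta)$. Then fix $k$ so large that \eqref{twobounds} holds, and let $K\to\infty$. The last bound tends to zero, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{support}]
Let $\delta<1/2$, and take $\tau,\ve$ from Lemma \ref{cont} with $R=2$. By Lemmas \ref{cone} and \ref{zero}, $(1-2\tau,0,0)\in\Gamma$. So with probability bounded away from zero, some path from $\pt{\tau,0}+Q_\ve$ to $\pt{1-\tau,0}+Q_\ve$ has cost at most $\delta q$. By the Harris inequality, this remains true when we also require the event of Lemma \ref{cont}. When both events occur, $S(0,Nx)\le3\delta q$. Hence $\pp(X_1\le3\delta)>0$.
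\end{proof}

\section{Proof that the upper tail of $X_L$ is thin}\label{upper}

The argument adapts the method of disjoint strips from \cite{gk84,kesten86} to the rescaled model.

\begin{prop}\label{thin}
For every $\Lambda>0$, we have $\pp(X_L>5L)\le e^{-\Lambda L}$ for all sufficiently large $L$.
\end{prop}

\begin{proof}
All constants chosen below depend on $\Lambda$, but not on $L$ or $k$. A \emph{block} is a pair of points $\pt{i,s},\pt{i+1,s}$ with $i\in\{0,\dots,L-1\}$. We call $i$ its \emph{slot}.

Put $\lambda:=\Lambda+3$. By Lemma \ref{expmom}, \eqref{indep} and H\"older's inequality, there is $C_\lambda\ge1$ such that any $n$ blocks in distinct slots satisfy
\begin{equation}\label{blocks}
\ee\exp\Bigl(\lambda\sum\hS_+/q\Bigr)\le C_\lambda^n,
\end{equation}
the sum being over these blocks. Choose $\delta\in(0,1/4)$ with $C_\lambda^{4\delta}\le e$.

\smallskip
\emph{Step 1: one of many strips is fast.} Put $G:=2/\delta$. Let $R'$ be given by Proposition \ref{confine} for $R=G$ and $\eta=1/G$. For a block starting at $u$, let $S^\square$ be the least cost of a path joining its ends inside $u+Q_{R'}$. Call the block \emph{good} if $S^\square\le Gq$.

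For each block, $\ee S_+\le q$ and $\pp(S\le Gq,\ S\ne S^\square)\le1/G$. Therefore
\[
\pp(\text{not good})\le\delta,\qquad\ee\bigl(S^\square_+\,1_{\text{good}}\bigr)\le2q.
\]
Call a height $s$ \emph{fast} if at most $2\delta L$ of its $L$ blocks are not good, and the sum of $S^\square_+$ over its good blocks is at most $3Lq$. After division by $q$, the summands are bounded, and they have bounded range of dependence. Hoeffding's inequality, applied to each of boundedly many independent subfamilies, gives $c>0$ such that a height fails to be fast with probability at most $e^{-cL}$, for large $L$.

Heights at least $3R'$ apart are independent. Choose $M$ with $cM\ge\Lambda+1$. Among any $M$ heights so separated, one is fast, except with probability $e^{-(\Lambda+1)L}$.

\smallskip
\emph{Step 2: all the strips can be reached.} Choose $\eta>0$ with
\[
(3\eta)^{\delta/(2D)}\le e^{-\Lambda-2}.
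\]
Take $\tau,\ve$ from Lemma \ref{cont}, with $R=2$ and with $\eta$ in place of $\delta$. A displacement $\pt{1,\pm\ve}$ is the sum of $\pt{\tau,\pm\ve}$ and $\pt{1-\tau,0}$. That lemma, Markov's inequality and \eqref{local} give
\[
\pp\bigl(\hS(u,u+\pt{1,\pm\ve})>G'q\bigr)\le3\eta,\qquad G':=1+1/\eta.
\]
Call such a move \emph{successful} if its value of $\hS$ is at most $G'q$. Let $J:=M\lceil3R'/\ve\rceil$, and call the heights $0,\ve,\dots,J\ve$ \emph{lanes}. They include $M$ heights that are at least $3R'$ apart.

Start at the origin. In each slot, move up one lane if that move is successful, and otherwise stay in the current lane. Suppose that the top lane is not reached within $\lfloor\delta L\rfloor$ slots. Then at least $\lfloor\delta L\rfloor-J$ moves, in distinct slots, have failed along one of at most $(3L)^J$ possible trajectories. By \eqref{indep}, for large $L$ this has probability at most
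\[
(3L)^J(3\eta)^{\delta L/(2D)}\le e^{-(\Lambda+1)L}.
\]
The same bound holds for the corresponding procedure run backwards in time from $\pt{L,0}$.

\smallskip
\emph{Step 3: the remaining blocks are cheap.} A \emph{route} is a sequence of lanes, indexed by $0,\dots,L$, that starts in lane $0$ and changes at most $2J$ times, each time to an adjacent lane. There are at most $(3L)^{2J}$ routes. By \eqref{blocks}, the probability that some set of at most $4\delta L$ blocks on some route has $\sum\hS_+>Lq$ is at most
\[
(3L)^{2J}\,2^L\,e^{L-\lambda L}\le e^{-(\Lambda+1)L}
\]
for large $L$.

\smallskip
Suppose that none of the four exceptional events occurs. Follow the forward trajectory of Step 2 until it reaches a chosen fast lane. Continue along that lane until the backward trajectory is met, and follow the latter to $\pt{L,0}$.

This route uses at most $2J$ successful moves. Its good blocks in the fast lane cost at most $3Lq$. It has at most $4\delta L$ other blocks, and they cost at most $Lq$. Thus
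\[
S(0,LNx)\le(2JG'+4L)q\le5Lq
\]
for large $L$. Letting $k\to\infty$ gives $\pp(X_L>5L)\le4e^{-(\Lambda+1)L}\le e^{-\Lambda L}$.
\end{proof}

\section{Proof of Theorem \ref{general}}\label{final}

We show that some $X_L$ is neither constant nor Gaussian. By \eqref{means} and Proposition \ref{support}, $X_1$ is not constant. If it is not Gaussian, we are done. So suppose that it is, and put $p:=\pp(X_1<-1)\in(0,1)$.

The triangle inequality and the Harris inequality give
\[
\pp\bigl(S(0,LNx)\le-Lq\bigr)\ge\prod_{i=0}^{L-1}\pp\bigl(S(iNx,(i+1)Nx)<-q\bigr).
\]
By rounding, each factor tends to $p$. Hence $\pp(X_L\le-L)\ge p^L$. Since $\ee X_L\ge0$, no $X_L$ is constant.

Suppose that $X_L$ is Gaussian, with variance $\sigma_L^2$. Its mean is non-negative, so
\[
p^L\le\pp(X_L\le-L)\le e^{-L^2/(2\sigma_L^2)}.
\]
Thus $L^2/\sigma_L^2\le2L\log(1/p)$. A standard Gaussian variable $Z$ satisfies $\pp(Z>t)\ge ce^{-t^2}$ for $t\ge0$, and therefore
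\[
\pp(X_L>5L)\ge\pp(Z>5L/\sigma_L)\ge c\,p^{50L}.
\]
For large $L$, this contradicts Proposition \ref{thin} with $\Lambda>50\log(1/p)$. So $X_L$ is not Gaussian for large $L$.

In either case we have found a value of $L$ for which $X_L$ is neither constant nor Gaussian. The first assertion of the theorem follows, with $n_k:=LN_{j_k}$ and $q_k:=2^{j_k}$.

Finally, suppose that $(T(0,nx)-a_n)/b_n$ converged to a standard Gaussian. By the convergence of types theorem, every non-degenerate subsequential limit of $T(0,nx)$, under any centering and scaling, would be Gaussian. The limit just constructed is not. \qed

\end{document}
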